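# The Riesz–Raikov theorem fails for every transcendental ratio

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Riesz–Raikov theorem says that $\frac1N\sum_{n<N}f(\theta^nx)\to\int_0^1f$ almost everywhere, for every integer $\theta\ge2$ and every integrable 1-periodic $f$. We answer the question whether it extends to all real $\theta>1$. It fails for every transcendental $\theta$, already at any order of integrability below $L\log L$. It holds for every rational $\theta$. For every algebraic $\theta$ it holds in $L(\log L)^2$, which improves Bourgain's $L^2$ theorem.

## 1. Introduction

Fix a real number $\theta>1$ and let $\mathbb T=\mathbb R/\mathbb Z$. For $f\in L^1(\mathbb T)$, viewed as a periodic function on $\mathbb R$, consider the property

$$A_Nf(x):=\frac1N\sum_{n=0}^{N-1}f(\theta^nx)\longrightarrow\int_0^1f\qquad\text{for a.e. }x\in\mathbb R.\tag{RR}$$

The best previous results known to me are the following.

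- (RR) holds for every $\theta$ if $f$ is Riemann integrable (Weyl; see [KN, Ch. 1, Cor. 4.3]).
- It holds for all $f\in L^1$ if $\theta$ is an integer (Raikov [Ra]). Riesz [Ri] deduced this from Birkhoff's theorem. That argument is unavailable for other $\theta$, since multiplication by $\theta$ does not act on $\mathbb T$.
- It holds for all $f\in L^2$ if $\theta$ is algebraic (Bourgain [B1]; the rational case is in [B2]). Lootgieter [L] extended this to algebraic expanding matrices, again in $L^2$.
- For a fixed $f\in L^2$, it holds for almost every $\theta$ (Rio [Rio]).

Baake, Haynes and Lenz [BHL] discuss the problem of integrable $f$ and non-integer $\theta$, and treat functions with finitely many controlled singularities.

Our main result shows that the Riesz–Raikov theorem is false for all but countably many $\theta$, including $e$ and $\pi$. No subsequence of the averages repairs it.

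**Theorem 1.** *Let $\theta>1$ be transcendental and let $\mathcal N\subset\mathbb N$ be infinite. Let $\Phi:[0,\infty)\to[0,\infty)$ be nondecreasing, with $\Phi(t)=o(t\log t)$ as $t\to\infty$. There is a nonnegative $f\in L^1(\mathbb T)$ with $\int_0^1\Phi(f)<\infty$ such that*
$$\limsup_{N\in\mathcal N}A_Nf(x)=+\infty\quad\text{for a.e. }x\in\mathbb R.$$

The failure is arithmetic. For ratios such as $3/2$ or $\sqrt2$ the full theorem is true.

**Theorem 2.** *If $\theta^m$ is rational for some integer $m\ge1$, then (RR) holds for every $f\in L^1(\mathbb T)$.*

**Theorem 3.** *If $\theta$ is algebraic, then (RR) holds whenever $\int_0^1|f|\log^2(2+|f|)<\infty$. In particular it holds in $L^p$ for every $p>1$.*

Two cases are not decided here: transcendental $\theta$ with $f\in L^p$, $1<p\le\infty$, and the endpoint $L^1$ for algebraic $\theta$ with no rational power.

**Method.** Fan, Fan and Li [FFL] study integer sequences by lifting them to a lattice and transferring maximal inequalities to model systems, following Calderón [C]. One source of their counterexamples is that a homomorphism to the circle can be prescribed freely on free generators, which for them are the primes.

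We apply this idea to the powers of a transcendental number, which freely generate an additive group. Kronecker's theorem realizes the prescribed homomorphisms, as in [BBB], and produces a flexible shift model. The counterexample in that model is inspired by the Blackwell–Dubins converse to dominated convergence [BD]. Theorem 2 combines Calderón transference with convexity. Theorem 3 uses a major and minor arc decomposition in the spirit of Bourgain.

## 2. Conventions

Write $Ug(x)=g(\theta x)$, $e_\xi(x)=e^{2\pi i\xi x}$, and $\|t\|_{\mathbb T}=\operatorname{dist}(t,\mathbb Z)$. The norms $\|\cdot\|_p$, and the measure $|E|$ of a 1-periodic set, are taken on $[0,1]$. The constants $c,C$ and those implied by $\lesssim$ depend only on $\theta$. A *dyadic* number is one of $1,2,4,\dots$.

If $g$ has a period at most $1$ and $\langle\cdot\rangle$ denotes the mean over a period, then

$$\|g\|_1\le2\langle|g|\rangle.\tag{1}$$

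To prove (RR) we may assume $f\ge0$. By dilation and reflection it suffices to treat $x\in[0,1]$. Splitting $n$ into residue classes modulo $m$ shows that (RR) for $\theta^m$ implies (RR) for $\theta$.

## 3. Transcendental ratios

In this section $\theta$ is transcendental, $J$ is a bounded interval, and $x$ is a uniform random point of $J$.

### 3.1. Transference

**Lemma 4.** *Let $X=\mathbb T^D$, let $v_1,\dots,v_L\in\mathbb R^D$, and let $V\subset X^L$ be a Borel set with null boundary. Let $\omega_1,\omega_2,\dots$ be uniform in $X$, independent of each other and of $x$. There are 1-periodic sets $E_m$ with $|E_m|\to|V|$ such that, for each $N$, the vector $(1_{E_m}(\theta^nx))_{0\le n<N}$ converges in law to*
$$\Big(1_V\big((\omega_{n+j}+\theta^nx\,v_j)_{1\le j\le L}\big)\Big)_{0\le n<N}.$$

*Proof.* The numbers $\theta,\dots,\theta^L$ are linearly independent over $\mathbb Q$. Apply Kronecker's theorem in each of the $D$ coordinates. It gives $\xi=\xi(m)\in\mathbb R^D$ and $k_1,\dots,k_L\in\mathbb Z^D$ with
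$$|k_j-\theta^j\xi-v_j|<1/m,\qquad \xi_1>m,\qquad \xi_{r+1}>m\xi_r .$$
Put $E_m=\{y:(k_jy)_{j\le L}\in V\}$. For fixed $n$, uniformly on $J$,
$$k_j\theta^nx=\theta^{n+j}\xi x+\theta^nx\,v_j+o(1).$$

Let $a_i\in\mathbb Z^D$ be finitely many vectors, not all zero. Then $\sum_i\theta^i\,a_i\cdot\xi=\sum_rP_r(\theta)\xi_r$ for integer polynomials $P_r$ that are not all zero. By transcendence and the growth of the $\xi_r$, this tends to infinity in modulus.

The Riemann–Lebesgue lemma now shows that $(x,(\theta^i\xi x \bmod 1)_{i\le L+N})$ converges in law to $(x,(\omega_i)_{i\le L+N})$. Each limiting vector $(\omega_{n+j}+\theta^nxv_j)_j$ is uniform in $X^L$, so it almost surely avoids $\partial V$. The convergence in law follows. The same argument on $[0,1]$ with $n=0$ gives $|E_m|\to|V|$. ∎

### 3.2. The construction

**Proposition 5.** *Let $K\ge1$ be an integer, let $\eta>0$, and let $\mathcal N\subset\mathbb N$ be infinite. There is a 1-periodic set $E$ with*
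$$|E|\le\frac{2^{1-K}}{K},\qquad \mathbb P\Big(\sup_{N\in\mathcal N}A_N1_E(x)\ge2^{-K-3}\Big)\ge1-5\eta .$$

Each point of the model will carry one of $K$ colours. Points of colour $k$ will have a large average at the $k$-th of $K$ widely separated times.

*Proof.* **The model.** Identify $\mathbb T$ with $[0,1)$. For $z\in\mathbb T^K$, let $\rho(z)$ be the largest index of a coordinate of $z$ that is at least $1/2$, and let $\rho(z)=0$ if there is none. For uniform $z$,
$$\mathbb P(\rho=0)=2^{-K},\qquad\mathbb P(\rho=k)=2^{k-1-K}\quad(1\le k\le K).$$

For an integer $R$ chosen below, let $X=\mathbb T\times\mathbb T\times(\mathbb T^K)^{\mathbb Z/R}$. Write its points as $w=(\alpha,\beta,(z_i)_{i\in\mathbb Z/R})$. Call $\alpha$ the *marker* of $w$, and define its *colour* by
$$\kappa(w)=\lfloor K\beta\rfloor+\sum_i\rho(z_i)\pmod K .$$
The set $V_i=\{w:\rho(z_i)=0,\ \kappa(w)=0\}$ has measure $2^{-K}/K$ and does not depend on the marker.

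Let $V$ consist of the points $(w_1,\dots,w_L)\in X^L$ that have a unique entry $w_j$ with smallest marker, this entry lying in $V_{j\bmod R}$. Then $|V|=2^{-K}/K$, and $\partial V$ is null.

For integers $s_1<\dots<s_K$ chosen below, put $v=(\theta^{-s_1},\dots,\theta^{-s_K})$. Let $v_j$ equal $v$ in the block $z_{j\bmod R}$ and $0$ in all other coordinates.

**Choice of $R$ and $\delta$.** Use the law of large numbers to choose $R$, and then choose $\delta>0$, so that a uniform $w\in X$ has both of the following properties with probability at least $1-2\eta$.

(a) For each $1\le k\le K$, at least $2^{k-2-K}R$ indices $i$ have $\rho(z_i)=k$.

(b) Every coordinate of every $z_i$ is at distance more than $\delta$ from $\{0,1/2\}$ in $\mathbb T$.

**Choice of the times.** Put $s_1=0$, and suppose $s_1<\dots<s_k$ have been chosen. For nonzero $a\in\mathbb Z^k$ we have $\sum_l a_l\theta^{-s_l}\ne0$. Weyl's metric theorem and Weyl's criterion therefore show that, for a.e. $x$, the points
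$$y_n=(\theta^{n-s_1}x,\dots,\theta^{n-s_k}x)$$
are equidistributed in $\mathbb T^k$ along each residue class of $n$ modulo $R$. Equidistribution is uniform over boxes. So we can choose $N_k\in\mathcal N$, larger than the previous times, such that the following holds with probability at least $1-\eta/K$.

(c) For each residue class modulo $R$ and each translate of $[0,1/2)^k$ in $\mathbb T^k$, at least $2^{-k-1}N_k/R$ integers $0\le n<N_k$ in that class have $y_n$ in that translate.

If $k<K$, choose $s_{k+1}>s_k$ so that $\theta^{N_k-s_{k+1}}|x|<\delta$ on $J$.

**Choice of $L$.** Let $\omega_p$ have the smallest marker among $\omega_1,\dots,\omega_{L+N_K}$. Take $L$ so large that $N_K<p\le L$ with probability at least $1-\eta$.

The coordinates of $\omega_p$ other than its marker are uniform. Hence, with probability at least $1-4\eta$, we have $N_K<p\le L$, the point $\omega_p=(\alpha,\beta,(z_i))$ satisfies (a) and (b), and (c) holds for every $k$. Assume all of this.

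**Counting visits to $V$.** Let $k\in\{1,\dots,K\}$ represent the colour of $\omega_p$. The vectors $v_j$ do not move markers. Thus, for $n<N_k$, the entry of $(\omega_{n+j}+\theta^nxv_j)_{j\le L}$ with smallest marker has index $j=p-n$. This entry is $\omega_p$ with the single block $z_i$, where $i\equiv p-n\pmod R$, replaced by $z_i+\theta^nxv$.

Suppose that $\rho(z_i)=k$ and that the first $k$ coordinates of $z_i+\theta^nxv$ lie in $[0,1/2)$. The other coordinates of $z_i$ lie in $(\delta,1/2-\delta)$ and move by less than $\delta$. So $\rho(z_i+\theta^nxv)=0$. The colour therefore drops by $k$ and becomes $0$. The entry lies in $V_i$, and the model visits $V$ at time $n$.

By (a) and (c), the number of such $n<N_k$ is at least
$$2^{k-2-K}R\cdot2^{-k-1}N_k/R=2^{-K-3}N_k .$$
Apply Lemma 4 with $N=N_K$, and take $E=E_m$ with $m$ large. ∎

### 3.3. Proof of Theorem 1

For each $m\ge1$, choose $K_m$ so large that $h_m=m2^{K_m}$ satisfies
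$$(h_m+\Phi(h_m))\,2^{1-K_m}/K_m\le2^{-m}.$$
This is possible because $\Phi(t)=o(t\log t)$. Proposition 5 gives $E_m$ with $|E_m|\le2^{1-K_m}/K_m$ such that
$$\sup_{N\in\mathcal N,\ N\ge m}A_N(h_m1_{E_m})\ge m/8$$
on $[-m,m]$, outside a set of measure at most $2^{-m}$.

Put $f=\sup_mh_m1_{E_m}$. Almost every point lies in only finitely many $E_m$. So $\int f\le1$ and $\int\Phi(f)\le\Phi(0)+1$. By Borel–Cantelli, $\limsup_{N\in\mathcal N}A_Nf=\infty$ almost everywhere. ∎

## 4. Rational ratios: proof of Theorem 2

We may assume $\theta=a/b$ in lowest terms. Since (RR) holds for continuous functions, it suffices by density and homogeneity to prove that, for $f\ge0$,

$$\big|\{x\in[0,1]:\sup_NA_Nf(x)>1\}\big|\lesssim\|f\|_1.\tag{2}$$

Work with functions having a rational period, and put $\|g\|_*=\langle|g|^2\rangle^{1/2}$. On these functions $U$ is invertible and preserves the mean. For rational $t>0$, let $R_tg$ be the average of the finitely many translates of $g$ by multiples of $t$. This is the orthogonal projection onto $t$-periodic functions, and it preserves every period of $g$.

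Below, $N$ ranges over the dyadic numbers up to an arbitrary bound $N^*$.

**Step 1: transference.** Apply the one-sided discrete Hardy–Littlewood inequality to the sequence $(U^nf(x))_{0\le n<L+N^*}$. Take means in $x$, divide by $L$, and let $L\to\infty$. This gives

$$\big\langle1_{\{\max_NA_Nf>1/4\}}\big\rangle\le4\|f\|_1.\tag{3}$$

This is a statement about a very long period. The task is to localize it to $[0,1]$.

**Step 2: convexity.** Let $\varphi(t)=\int_0^t\min(s,1)\,ds$. Since $0\le\varphi''\le1$,
$$\varphi(s)-\varphi(m)-\varphi'(m)(s-m)\ge\tfrac12(\varphi'(s)-\varphi'(m))^2 .$$
Taking $m=(s+t)/2$ and averaging with the same inequality for $t$ gives
$$\tfrac12(\varphi(s)+\varphi(t))-\varphi\big(\tfrac{s+t}2\big)\ge\tfrac18(\varphi'(s)-\varphi'(t))^2 .$$

Put $u_N=\min(A_Nf,1)$ and $\varepsilon_N=\|u_N-U^Nu_N\|_*$. Since $A_{2N}f=\frac12(A_Nf+U^NA_Nf)$, we obtain $\varepsilon_N^2\le8\langle\varphi(A_Nf)\rangle-8\langle\varphi(A_{2N}f)\rangle$. Hence

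$$\sum_N\varepsilon_N^2\le8\|f\|_1.\tag{4}$$

**Step 3: shortening the period.** The function $u_N$ has period $b^N$, so $U^{-N}u_N$ has period $a^N$. Therefore
$$\|u_N-R_{a^N}u_N\|_*\le\|u_N-U^{-N}u_N\|_*=\varepsilon_N .$$
The function $R_{a^N}u_N$ has the coprime periods $a^N$ and $b^N$, so it has period $1$.

Fix an integer $r_0\ge1$ with $\theta^{r_0}\ge b$, and let $r_0\le r<2r_0$. Put $v_N=U^{rN}u_N$ and $w_N=R_1v_N$. We have $\|v_N-u_N\|_*\le r\varepsilon_N$, and $u_N$ is within $\varepsilon_N$ of a 1-periodic function. Thus
$$\|v_N-w_N\|_*\le(r+1)\varepsilon_N,\qquad\|u_N-w_N\|_*\le(2r+1)\varepsilon_N .$$

The set $\{\max_Nw_N>1/2\}$ is 1-periodic, so its measure equals its mean density. By (3), (4) and Chebyshev's inequality for $u_N-w_N$, this measure is $\lesssim\|f\|_1$.

The function $v_N-w_N$ has period $b^N\theta^{-rN}\le1$. So (1) and (4) give $\sum_N\|v_N-w_N\|_2^2\lesssim\|f\|_1$.

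If $U^{rN}A_Nf(x)>1$, then $v_N(x)=1$. In that case either $w_N(x)>1/2$ or $|v_N(x)-w_N(x)|\ge1/2$. Letting $N^*\to\infty$, we conclude that
$$G_rf:=\sup_{N\text{ dyadic}}U^{rN}A_Nf$$
is of weak type $(1,1)$ on $[0,1]$.

**Step 4: conclusion.** The intervals $[rN,(r+1)N)$, with $N$ dyadic and $r_0\le r<2r_0$, partition $[r_0,\infty)$. Those that meet $[0,M)$ lie in $[0,2M)$. Hence
$$\sup_MA_Mf\le\sum_{n<r_0}U^nf+2\max_rG_rf,$$
which proves (2). ∎

## 5. Algebraic ratios: proof of Theorem 3

From now on $N$ is dyadic, and $B_N=\frac1N\sum_{N\le n<2N}U^n$. For $f\ge0$,
$$A^*f:=\sup_{M\ge1}A_Mf\le f+2\sup_NB_Nf .$$

Replace $\theta$ by a power so that no quotient of two distinct conjugates is a root of unity. Let $F=\mathbb Q(\theta)$, with ring of integers $\mathcal O$. Let $\sum_{j=0}^dp_jX^j\in\mathbb Z[X]$ be the primitive minimal polynomial of $\theta$.

We use three published results.

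- **Zeros of recurrences** [ESS, Thm. 1.2]. If $\alpha_j,\theta_j\neq0$ and no $\theta_i/\theta_j$ with $i\ne j$ is a root of unity, then the number of integer zeros of $n\mapsto\sum_{j\le d}\alpha_j\theta_j^n$ is bounded in terms of $d$. Apply this to $\operatorname{Tr}(\alpha\theta^n)$ for $\alpha\in F^\times$. It gives $Z\ge1$ such that any $Z$ distinct powers of $\theta$ span $F$ over $\mathbb Q$.
- **Rényi** [Re]. The map $\tau y=\{\theta y\}$ on $[0,1)$ has an invariant probability density that is bounded above and bounded away from zero.
- **Rota** [Ro], combined with Doob's inequality. A self-adjoint Markov operator $P$ on a probability space satisfies $\|\sup_n|P^{2n}g|\|_p\le\frac p{p-1}\|g\|_p$ for $p>1$.

We also use a standard inequality. If every interval of length $1$ contains at most $R$ of the real numbers $\xi_\nu$, counted with multiplicity, then

$$\Big\|\sum_\nu c_\nu e_{\xi_\nu}\Big\|_2^2\lesssim R\sum_\nu|c_\nu|^2.\tag{5}$$

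To prove it, majorize $1_{[0,1]}$ by an integrable function with compactly supported Fourier transform, and apply Schur's test.

### 5.1. Lifetimes of frequencies

Define the *lifetime* $T(k)\in\{0,1,\dots,\infty\}$ of an integer $k$ as the supremum of the integers $T$ such that
$$\|k\theta^i\|_{\mathbb T}\le\theta^{-T}\qquad(0\le i\le T).$$

**Lemma 6.** *There is $C_0$ such that the following hold for all integers $k$, $m\ge2$ and $w\ge1$.*

*(a) $T(mk)\ge T(k)-C_0\log m$. If $T(k)\ge C_0\log m$, then $T(mk)\le2T(k)$.*

*(b) If $T(k)\ge C_0w$ and $k'$ is the integer nearest to $k\theta^w$, then $T(k)/3\le T(k')\le3T(k)$.*

*Proof.* We take $C_0$ large. Note that if $\xi$ is real and integers $u_i$ satisfy $|u_i-\xi\theta^i|<1/\sum_j|p_j|$ on a range of $i$, then they satisfy the recurrence $\sum_jp_ju_{i+j}=0$ on that range.

(a) The first assertion follows from $\|mt\|_{\mathbb T}\le m\|t\|_{\mathbb T}$.

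For the second, suppose that $C_0\log m\le T=T(k)<\infty$ and $T(mk)\ge2T$. The integers $u_i$ nearest to $mk\theta^i$, for $0\le i\le2T$, satisfy the recurrence. Also $m\mid u_i$ for $i<d$, because $m\theta^{-T}<1/2$.

Let $\ell$ be a prime factor of $m$. Solve the recurrence modulo $\ell$ for the term with the highest coefficient not divisible by $\ell$. Induction gives $\ell\mid u_i$ for $i\le2T-d$. Divide by $\ell$ and repeat with $m/\ell$. We obtain $m\mid u_i$ for $i\le2T-d\log_2m$, and in particular for $i\le T+1$. Then $\|k\theta^i\|_{\mathbb T}\le\theta^{-2T}$ for $i\le T+1$, contradicting $T(k)=T$.

(b) Let $T$ be an integer with $C_0w\le T\le T(k)$, and put $t=\lceil T/3\rceil$. For $i\le t$,
$$\|k'\theta^i\|_{\mathbb T}\le\theta^{-T}+\theta^{i-T}\le\theta^{-t}.$$
This proves the lower bound.

Now suppose that $T=T(k)<\infty$ and $T(k')\ge3T$. For $0\le i\le w+3T$, write the integer nearest to $k'\theta^{i-w}$ as $u_i=k'\theta^{i-w}+\epsilon_i$. Then $u_0=k$. Moreover $|\epsilon_i|\le2\theta^{-T}$ for $i\le w$, and $|\epsilon_i|\le\theta^{-3T}$ for $i\ge w$.

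So $(u_i)$ satisfies the recurrence, and hence so does $(\epsilon_i)$. Running it backwards gives $|\epsilon_i|\le e^{Cw}\theta^{-3T}$ for all $i$. Since $k\theta^i=u_i-\epsilon_i+\epsilon_0\theta^i$, for $i\le T+1$ we get
$$\|k\theta^i\|_{\mathbb T}\le2e^{Cw}\theta^{1-2T}\le\theta^{-T-1}.$$
This is again a contradiction. ∎

**Lemma 7.** *Put $\gamma=Z+2$. There are an integer $s_0$ and positive integers $Q_s$, with $2Q_s\mid Q_{s+1}$, such that for $s\ge s_0$ we have $\log Q_s\le2^{\gamma s}$ and the following property. If $N\ge2^{2\gamma s}$ and $I$ is an interval of length $1$, the number of pairs $(k,n)$ with*
$$N\le n<2N,\qquad k\theta^n\in I,\qquad T(Q_sk)<4^{-s}N$$
*is $\lesssim2^{-s}N$.*

*Proof.* Fix an integral basis $\omega_1,\dots,\omega_d$ of $\mathcal O$, and put $L=2^s$. Let $S$ be a set of $Z$ integers in $[0,L)$. By Cramer's rule there is a positive integer $q_S\le e^{CL}$ such that each $q_S\omega_j$ is an integer combination of the $\theta^i$, $i\in S$, with coefficients bounded by $e^{CL}$. Put $Q_0=1$ and $Q_s=2Q_{s-1}\prod_Sq_S$. Then $\log Q_s\lesssim L^{Z+1}$, which gives the stated bound for large $s$.

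Next, for $D\ge1$ and $0\le i\le D$, we can write

$$\theta^i=\alpha+\theta^D\beta\quad\text{with }\alpha,\beta\in\mathcal O\text{ having coordinates bounded by }e^{CD}.\tag{6}$$

Indeed, comparing valuations at each prime ideal shows that $\theta^i\in\mathcal O+\theta^D\mathcal O$. Choose a positive integer $a$ with $a\theta\in\mathcal O$. We may reduce $\beta$ modulo $a^D\mathcal O$, which bounds $\beta$ and then $\alpha$.

Let $E$ be the set of $n$ occurring in the pairs to be counted. Each such $n$ determines $k=k_n$. For $n'\le n$ in $E$, we have $|k_n\theta^{n-n'}-k_{n'}|\le\theta^{-N}$.

Cut $[N,2N)$ into blocks of length $L$. Call a block *rich* if it contains at least $Z$ elements of $E$. Suppose $n$ and $n-D$ are the largest elements of $E$ in two different rich blocks, with $D>0$, and put $k=k_n$. There are then $Z$-element sets $S,S'\subset[0,L)$ such that $\|k\theta^i\|_{\mathbb T}\le\theta^{-N}$ for $i\in S\cup(D+S')$.

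It follows that $Q_sk\omega_j$ and $Q_sk\theta^D\omega_j$ are within $Q_se^{CL}\theta^{-N}$ of integers. By (6),
$$\|Q_sk\theta^i\|_{\mathbb T}\le Q_se^{C(L+D)}\theta^{-N}\qquad(0\le i\le D).$$
If $D\le cN$, with $c$ small and $s_0$ large, this is at most $\theta^{-D}$. Then $D\le T(Q_sk)<L^{-2}N$.

Cover $[N,2N)$ by $O(1)$ intervals of length $cN$. We conclude that the rich blocks contain $\lesssim L^{-2}N+L$ integers in total. The other blocks contain at most $ZN/L$ elements of $E$. Hence $\#E\lesssim N/L$. ∎

Write $T_s(k)=T(Q_sk)$. Let $\Pi^s_N$ be the Fourier projection onto $\{k:T_s(k)\ge4^{-s}N\}$. Lemma 7 and (5) give

$$\|B_Nf\|_2^2\lesssim2^{-s}\|f\|_2^2\qquad\text{if }\ \Pi_N^sf=0,\ \ N\ge2^{2\gamma s},\ \ s\ge s_0.\tag{7}$$

We enlarge $s_0$ below whenever necessary.

### 5.2. Long-lived frequencies

Define
$$\psi(k)=\sum_{J\text{ dyadic}}\frac{1-\phi_J(k)}J,\qquad\phi_J(k)=\exp\Big(-\theta^{2J}\sum_{i=0}^J\sin^2(\pi k\theta^i)\Big).$$
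If $J>T(k)$, then $1-\phi_J(k)\ge1-e^{-4}$. If $J\le T(k)/2$, then $1-\phi_J(k)\lesssim J\theta^{-T(k)}$. At most one $J$ lies between these ranges. Hence

$$\psi(k)\asymp\frac1{1+T(k)}.\tag{8}$$

Each $\phi_J$ is the Fourier transform of a symmetric compound Poisson law on $\mathbb T$. So is $k\mapsto e^{-t\psi(Qk)}$, for $t\ge0$ and any positive integer $Q$. Let $P_t^Q$ be the corresponding convolution semigroup, and put $P_t=P_t^1$. Rota's inequality applies to $\sup_{t\in\mathbb N}|P_tg|$.

Fix an integer $\Lambda\ge\max(3,C_0)$ with $\theta^\Lambda\ge4$. Let $\Gamma_N$ be the Fourier projection onto $\{k:T(k)\ge\Lambda N\}$. For 1-periodic $g$ put
$$B_N^Qg(x)=\frac1N\sum_{N\le n<2N}g(\theta^nx/Q).$$
When $\theta^N\ge Q$, these operators are uniformly bounded on $L^2$ by (1).

**Lemma 8.** *Fix $Q$, and let $N$ range over the dyadic numbers with $\theta^N\ge Q$. There are positive linear operators $M_N$ such that, uniformly in $Q$:*

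*(i) $\|\sup_N|M_Ng|\|_p\lesssim(p-1)^{-1}\|g\|_p$ for $1<p\le2$;*

*(ii) $\|B_N^Qg-M_Ng\|_2^2\lesssim\|g-\Gamma_Ng\|_2^2+2^{-N}\|g\|_2^2$;*

*(iii) $\|\sup_N|B^Q_N\Gamma_Ng|\|_2\lesssim\|g\|_2$.*

*Proof.* Put $n_0=\lfloor\log_\theta Q\rfloor$ and $\lambda=\theta^{n_0}/Q\in(1/\theta,1]$. Define
$$M_Ng(x)=\frac1N\sum_{N\le n<2N}g\big(\tau^{n-n_0}(\lambda x)\big).$$
Part (i) follows from Rényi's theorem and the maximal ergodic theorem.

Both operators in (ii) are uniformly bounded on $L^2$, so we may assume $g=\Gamma_Ng$. For $m<2N$, the map $\tau^m$ has at most $(2\theta)^m$ affine branches, each of slope $\theta^m$. On each branch $\theta^my=\tau^my+t$, where $t=\sum_{i<m}d_i\theta^i$ with integers $0\le d_i\le\theta$. Every frequency $k$ of $g$ satisfies $\|kt\|_{\mathbb T}\lesssim N\theta^{-\Lambda N}$. Changing variables on each branch and using Parseval's identity gives
$$\int_0^1|g(\theta^my)-g(\tau^my)|^2dy\lesssim2^mN^2\theta^{-2\Lambda N}\|g\|_2^2\lesssim2^{-N}\|g\|_2^2 .$$
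Averaging over $m=n-n_0$ proves (ii).

By (ii), it suffices to prove (iii) with $M_N$ in place of $B^Q_N$. By (8),
$$\sum_N\|\Gamma_Ng-P_Ng\|_2^2\lesssim\|g\|_2^2,$$
so we may also replace $\Gamma_Ng$ by $P_Ng$. Finally, $|M_NP_Ng|\le M_N(\sup_{t\in\mathbb N}|P_tg|)$. Apply (i) and Rota's inequality. ∎

### 5.3. The remaining frequencies

Put $H_s=2^{4\gamma s}$.

**Proposition 9.** *For $s\ge s_0$,*
$$\Big\|\sup_{N\ge H_s}|B_N(f-\Pi_N^sf)|\Big\|_2\lesssim2^{-s/3}\|f\|_2 .$$

*Proof.* We may assume that $f$ is a trigonometric polynomial. Let $\sigma(N)$ be the largest $\sigma$ with $H_\sigma\le N$. Then
$$1-\Pi_N^s=(1-\Pi_N^{\sigma(N)})+\sum_{s<\sigma\le\sigma(N)}(\Pi_N^\sigma-\Pi_N^{\sigma-1}).$$
Each value of $\sigma(N)$ occurs $O(1)$ times. Bounding the supremum by a square sum and using (7), the first term contributes $O(2^{-s/2}\|f\|_2)$. It remains to show that, for each $\sigma>s$,

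$$\Big\|\sup_{N\ge H_\sigma}|B_N(\Pi_N^\sigma-\Pi_N^{\sigma-1})f|\Big\|_2^2\lesssim\sigma2^{-\sigma}\|f\|_2^2.\tag{9}$$

Put $Q=Q_\sigma$, $W=2^{2\gamma\sigma}$ and $b=C_0\log(Q_\sigma/Q_{\sigma-1})$. For $N\ge H_\sigma=W^2$, we have $b\le4^{-\sigma}W\le 4^{-\sigma}N$ and $\theta^N\ge Q$. By the first part of Lemma 6(a), $\Pi_N^\sigma-\Pi_N^{\sigma-1}$ is the projection onto
$$\Delta_N=\{k:T_{\sigma-1}(k)<4^{1-\sigma}N,\ \ T_\sigma(k)\ge4^{-\sigma}N\}.$$

Consider first the $k\in\Delta_N$ with $T_\sigma(k)<\Lambda N$. A given $k$ is of this kind for only $O(\sigma)$ values of $N$. Their contribution satisfies (9), by (7) at level $\sigma-1$ and a square sum.

By the second part of Lemma 6(a), the other elements of $\Delta_N$ are exactly the $k$ with $T_{\sigma-1}(k)<b$ and $T_\sigma(k)\ge\Lambda N$. Call this set $\mathcal C_N$. Put $\mathcal C=\mathcal C_{H_\sigma}$ and $f_N=\sum_{k\in\mathcal C_N}\hat f(k)e_k$. We must bound $\sup_N|B_Nf_N|$.

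For $k\in\mathcal C$ and $W\le w<2W$, let $k_w$ be the integer nearest to $Qk\theta^w$. Apply Lemma 7 at level $\sigma-1$, with $W$ in place of $N$. It shows that a given integer equals $k_w$ for $\lesssim2^{-\sigma}W$ pairs $(k,w)$. Hence, for any coefficients $a_{k,w}$,

$$\Big\|\frac1W\sum_{k\in\mathcal C}\sum_wa_{k,w}e_{k_w}\Big\|_2^2\lesssim\frac{2^{-\sigma}}W\sum_{k,w}|a_{k,w}|^2.\tag{10}$$

Define
$$g_N=\frac1W\sum_{k\in\mathcal C_N}\sum_w\hat f(k)e_{k_w},\qquad g=g_{H_\sigma}.$$
By Lemma 6(b), $g_N-\Gamma_Ng$ involves only pairs with $\Lambda N/3\le T_\sigma(k)\le3\Lambda N$. So (10) gives
$$\|g\|_2^2+\sum_{N\ge H_\sigma}\|g_N-\Gamma_Ng\|_2^2\lesssim2^{-\sigma}\|f\|_2^2 .$$
Lemma 8(iii) now yields

$$\Big\|\sup_{N\ge H_\sigma}|B_N^Qg_N|\Big\|_2^2\lesssim2^{-\sigma}\|f\|_2^2.\tag{11}$$

It remains to compare $B_Nf_N$ with $B^Q_Ng_N$. Cancelling common terms gives $\|B_Nf_N-B_NB_Wf_N\|_2\lesssim(W/N)\|f\|_2$.

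To pass from $B_NB_Wf_N$ to $B_N^Qg_N$, we replace each frequency $k\theta^{n+w}$ by $k_w\theta^n/Q$. The change $\delta$ in this frequency satisfies $|\delta|\le\theta^{2N-\Lambda N}\le\theta^{-N}$. For fixed $n$ and $w$, expand $e^{2\pi i\delta x}$ in its power series, and apply (1) and Parseval's identity to each power. The resulting error has norm $\lesssim\theta^{-N}\|f\|_2$.

Summed over $N\ge W^2$, the two errors are $\lesssim W^{-1}\|f\|_2$. Together with (11), this proves (9). ∎

### 5.4. Conclusion

**Proposition 10.** *If $0\le f\le1$ and $\|f\|_1\le\varepsilon\le1$, then $\|A^*f\|_1\lesssim\varepsilon\log^2(2/\varepsilon)$.*

*Proof.* We may assume $\varepsilon=2^{-j}$ with $j\ge s_0$. Put $s=2j$ and $Q=Q_s$, so that $2^{-s/3}\|f\|_2\le\varepsilon$. By (1), the $O(j)$ values $N<H_s$ contribute $O(j\varepsilon)$.

For $N\ge H_s$, put
$$f_N^-=P^Q_{8^{-s}N}f,\qquad f_N^+=P^Q_{8^sN}f .$$
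Since $u\le2v+2(\sqrt u-\sqrt v)^2$ for $u,v\ge0$,

$$B_Nf\le|B_N(f-f_N^-)|+2B_Nf_N^++2B_N\Big[\Big(\sqrt{f_N^-}-\sqrt{f_N^+}\Big)^2\Big].\tag{12}$$

We bound in $L^1$ the supremum of each term over $N\ge H_s$.

*First term.* Write $f-f_N^-=(f-\Pi_N^sf)+\Pi_N^s(f-f_N^-)-(1-\Pi_N^s)f_N^-$. By (8) and Parseval's identity,
$$\sum_N\|\Pi_N^s(f-f_N^-)\|_2^2\lesssim4^{-s}\|f\|_2^2,\qquad\sum_N\|(1-\Pi_N^s)f_N^-\|_2^2\lesssim s\|f\|_2^2 .$$
Apply Proposition 9 to the first piece, (1) to the second, and (7) to the third. The total is $\lesssim2^{-s/3}\|f\|_2\le\varepsilon$.

*Second term.* Put $g(x)=f(Qx)$. Then $B_Nf_N^+=B_N^QP_{8^sN}g$. By Lemma 8(ii) and (8),
$$\sum_{N\ge H_s}\|(B_N^Q-M_N)P_{8^sN}g\|_2^2\lesssim(e^{-c8^s}+2^{-H_s})\|f\|_2^2\lesssim\varepsilon^2 .$$
With $p=1+1/j$, Lemma 8(i) and Rota's inequality give
$$\Big\|\sup_NM_NP_{8^sN}g\Big\|_p\lesssim j^2\varepsilon^{1/p}\lesssim j^2\varepsilon .$$

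*Third term.* Let $\mathcal E(t)=\int P_t^Qf\,\log P_t^Qf$. By Jensen's inequality, $\mathcal E$ is nonincreasing and takes values in $[\varepsilon\log\varepsilon,0]$.

Put $h=P_t^Qf$, and let $\mu$ be the symmetric convolution kernel of $P_u^Q$. The inequality $a\log(a/b)-a+b\ge(\sqrt a-\sqrt b)^2$ gives
$$\mathcal E(t)-\mathcal E(t+u)\ge\iint\Big(\sqrt{h(x)}-\sqrt{P^Q_uh(x-y)}\Big)^2d\mu(y)\,dx\ge\Big\|\sqrt h-\sqrt{P^Q_{2u}h}\Big\|_2^2 .$$
The last step uses the convexity of $b\mapsto(\sqrt a-\sqrt b)^2$. Consequently,
$$\Big\|\sqrt{f_N^-}-\sqrt{f_N^+}\Big\|_2^2\le\mathcal E(8^{-s}N)-\mathcal E(8^sN).$$
The sum over dyadic $N$ is at most $6s\,\varepsilon\log(1/\varepsilon)\lesssim j^2\varepsilon$. By (1), this bounds the last term of (12). ∎

*Proof of Theorem 3.* A bounded $f$ is an $L^1$ limit of uniformly bounded continuous functions. So Proposition 10 and Weyl's theorem give (RR) for bounded $f$.

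Now let $f\ge0$ lie in $L(\log L)^2$. Put $E_m=\{2^{m-1}<f\le2^m\}$. Proposition 10, with $\varepsilon=|E_m|+4^{-m}$, gives
$$\big\|A^*(f1_{\{f>2^{m_0}\}})\big\|_1\lesssim\sum_{m>m_0}2^mm^2\big(|E_m|+4^{-m}\big).$$
The right side tends to $0$ as $m_0\to\infty$. Since (RR) holds for the bounded part $f1_{\{f\le2^{m_0}\}}$, it holds for $f$. ∎
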